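\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\an}{^{\rm an}}
\newcommand{\Gm}{\mathbf{G}_m}

\title{The Hasse principle for quadratic forms over function fields of $p$-adic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a quadratic form of dimension at least 11 over the function field of a $p$-adic surface is isotropic if it is isotropic over all completions. The bound is best possible: there are counterexamples in every dimension from 3 to 10.
\end{abstract}

\section*{Introduction}

The Hasse--Minkowski theorem has an analogue for function fields of $p$-adic curves, and it is natural to ask what remains of it for $p$-adic surfaces. In this paper we determine exactly the dimensions in which quadratic forms over the function fields of such surfaces satisfy the Hasse principle.

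Let $E$ be the function field of a $p$-adic curve. The two basic results on isotropy over $E$ are the following.
\begin{enumerate}
\item The $u$-invariant of $E$, that is, the largest dimension of an anisotropic form, is 8. Parimala and Suresh ([PS]) proved this for $p\neq 2$. Using work of Heath-Brown ([HB]), Leep ([L]) obtained the bound $2^{n+2}$ in transcendence degree $n$, for all $p$.
\item A form over $E$ of dimension at least 3 is isotropic if it is isotropic over all completions. Colliot-Th\'el\`ene, Parimala and Suresh ([CPS]) proved this for $p\neq2$ and discrete valuations, by the patching method of Harbater, Hartmann and Krashen ([HHK]). Mehmeti ([M]) proved it for rank one valuations, over any complete base field of characteristic not 2.
\end{enumerate}
In higher dimension, counterexamples to the Hasse principle were given by Auel and Suresh ([AS]) over algebraically closed base fields, and by Cassady ([Ca]) for restricted sets of valuations.

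For an extension $K$ of a complete field $k$, let $V(K)$ be the set of nontrivial rank one valuations of $K$ which either extend the valuation of $k$ or are trivial on $k$. Our main result is the following.

\paragraph*{Theorem.} Let $k$ be a $p$-adic field, with $p=2$ allowed.
\begin{enumerate}
\item[(i)] Let $K$ be the function field of a surface over $k$, and $q$ a quadratic form over $K$ of dimension at least 11. If $q$ is isotropic over $K_v$ for all $v\in V(K)$, then $q$ is isotropic over $K$. If $p\neq2$, it is enough to consider divisorial discrete valuations.
\item[(ii)] There is an abelian surface over $k$ whose function field $K$ has, in each dimension from 3 to 10, an anisotropic form which is isotropic over $K_v$ for all $v\in V(K)$.
\end{enumerate}

We prove (i) over any complete discretely valued field of characteristic zero, with 11 replaced by $u_1+3$, where $u_1$ bounds the $u$-invariants of function fields of curves. With no assumption on the residue field, we also show that a form of dimension at least 5 is isotropic if all its local Witt indices are at least 2 (see 4.2). In transcendence degree $n\geq3$ we obtain only the negative half: there are counterexamples of dimension $2^{n+1}+2$ (see 5.2). We do not know whether the principle holds above that dimension.

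To prove (i), we write $K=E(C)$ for a curve $C$ over $E$, and consider the $E$-variety of zeros of $q$ of a given large degree. This use of a space of sections follows de Jong, He and Starr ([JHS]) and, for quadric surfaces, Hassett and Tschinkel ([HT]). The variety has no evident transitive group action, so patching for homogeneous spaces is not available. The key point is that it satisfies weak approximation over the finite extensions of $E$ which carry the local zeros. This comes down to the isotropy of forms of dimension $\dim q-2$ over $p$-adic curves, and it is here that $u(E)=8$ gives the bound 11. Weak approximation and a theorem of Koll\'ar ([Ko]) allow us to join the local zeros by very free rational curves, along which we glue them. For the analytic approach to sections of rationally connected fibrations, compare ([BW]) and ([W]).

\section*{1. Preliminaries}

Quadratic forms over fields are assumed nondegenerate, and $i(q)$ denotes the Witt index. We refer to ([Sc]) for Springer's theorems on odd degree extensions and on complete fields, and to ([B1]) and ([FP]) for analytic geometry.

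\paragraph*{Theorem 1.1} (Mehmeti, [M], Introduction and \S3) Let $L$ be a field of characteristic not 2, complete for a nontrivial rank one valuation, and let $L'$ be the function field of a curve over $L$. A form over $L'$ of dimension at least 3 which is isotropic over $L'_v$ for all $v\in V(L')$ is isotropic.

\vskip 3mm

Applying this twice, we see that a form over $L'$ of dimension at least 5 has Witt index at least 2 if this holds over every $L'_v$.

\paragraph*{Lemma 1.2} Let $L$ be a field of characteristic zero, henselian for a rank one valuation, with completion $\hat L$. An $L$-variety with an $\hat L$-point has an $L$-point.

\paragraph*{Proof.} Replacing the variety by an open subset of the Zariski closure of the point, we may assume that it is \'etale over an affine space. By the implicit function theorem, the fibre over some nearby $L$-point of the affine space has an $\hat L$-point. This point is algebraic over $L$, and $L$ is algebraically closed in $\hat L$. \hfill $\Box$

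\vskip 3mm

A smooth geometrically integral variety $S$ over a field $L$ satisfies {\it weak approximation} if $S(L)$ is dense in $\prod S(L_v)$ for every finite set of inequivalent nontrivial rank one valuations of $L$. This property is a stable birational invariant, and it holds for rational varieties. In characteristic zero, we call $S$ {\it rationally connected} if a smooth projective model of $S$ is so over the algebraic closure.

From now on, $k$ is a complete discretely valued field of characteristic zero, with ring of integers $\calo_k$ and parameter $\pi$. A valuation of a finitely generated extension $K$ of $k$ is {\it divisorial} if it comes from a point of codimension one on a regular proper model of $K$ over $\calo_k$.

\paragraph*{Lemma 1.3} Suppose that the residue characteristic of $k$ is not 2. Let $K$ be the function field of a surface over $k$ and $q$ a form over $K$. If $i(q_{K_v})\geq j$ for all divisorial $v$, then $i(q_{K_v})\geq j$ for all $v\in V(K)$.

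\paragraph*{Proof.} Diagonalize $q$. By resolution and embedded resolution for excellent threefolds ([CP], [CJS]), there is a regular proper model of $K$ on which the divisors of the coefficients are supported on a strict normal crossings divisor. Let $x$ be the centre of $v\in V(K)$; it is not the generic point. For a suitable regular system of parameters $t_1,\dots,t_s$ at $x$, we have
$$q\simeq \perp_{I\subset\{1,\dots,s\}}\Big(\prod_{l\in I}t_l\Big)q_I,$$
where the $q_I$ are diagonal forms whose coefficients are units at $x$. Let $j_0$ be the sum of the Witt indices of their reductions at $x$. Hensel's lemma gives $i(q_{K_v})\geq j_0$. Springer's theorem, applied successively to $t_1,\dots,t_s$, shows that the Witt index over the completion at $t_1$ is at most $j_0$. Hence $j_0\geq j$. \hfill $\Box$

\vskip 3mm

Let $Y$ be a smooth projective connected curve over $k$, with function field $E$ and Berkovich analytification $Y\an$. Let $\calm$ be the sheaf of meromorphic functions, so that $\calm(Y\an)=E$. A point $y\in Y\an$ defines a valuation in $V(E)$; if $y$ is a rigid point, we take the order of vanishing at $y$. Let $E_y$ be the completion. Then $E\subset\calm_y\subset E_y$, and the valued field $\calm_y$ is henselian ([B2], 2.1.5 and 2.3.3). So is the algebraic closure of $E$ in $\calm_y$. Reduced affinoid algebras are given their spectral norms.

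The next lemma is an analytic form of the usual covering in field patching.

\paragraph*{Lemma 1.4} For any open covering of $Y\an$, there are a nonconstant $f\in E$ and a positive real number $r\notin|k^*|^{\mathbf Q}$ such that every connected component of $\{|f|\leq r\}$ and of $\{|f|\geq r\}$ lies in a member of the covering.

\paragraph*{Proof.} Refine the covering by finitely many strictly affinoid domains. By Raynaud's theory ([BL]), there is a regular projective model of $Y$ for which each of them is the tube of an open subset of the special fibre. Choose a finite set $\mathcal P$ of closed points which meets every component $\Gamma$ of the special fibre and contains their points of intersection. Enlarge it so that each $\Gamma\setminus\mathcal P$ lies in one of these open subsets.

Choose an effective horizontal divisor meeting the special fibre exactly in $\mathcal P$. It is ample, so some multiple of it has a section $f$ which generates at every point of $\mathcal P$. View $f$ as an element of $E$. Then $\{|f|>1\}$ is the disjoint union of the open tubes of the points of $\mathcal P$, and $\{|f|\leq1\}$ is the disjoint union of the compact tubes of the sets $\Gamma\setminus\mathcal P$. Each tube lies in a member of the covering. By compactness, any $r>1$ outside $|k^*|^{\mathbf Q}$ and close enough to 1 will do. \hfill $\Box$

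\paragraph*{Lemma 1.5} Let $W\subset Y\an$ be strictly affinoid and $M=\calm(W)$. Let $X$ be a closed subscheme of an affine space over $M$, and suppose that the first $m$ coordinates $u$ are \'etale at $x\in X(M)$. Let $\theta\in X(M[[z_1,\dots,z_m]])$ be the unique point with $\theta(0)=x$ and $u(\theta(z))=u(x)+z$. Then there is a non-zero-divisor $\delta\in\calo(W)$ such that $\theta(\delta z)-x$ has coefficients in $\calo(W)$ and converges on the closed unit polydisc.

\paragraph*{Proof.} We may assume that $W$ is connected. Write $\theta(z)-x=(z,w(z))$. Then $w$ is the solution of a system $w=P(z,w)$, where the polynomials $P$ have coefficients in $M$ and lie in the ideal $(z)+(w)^2$. Put $z=\delta_0^2z'$ and $w=\delta_0w'$, where $\delta_0$ is a common denominator of the coefficients times a high power of $\pi$. The resulting system $w'=P'(z',w')$ has coefficients in $\calo(W)$ of norm at most 1, and so has its solution. Take $\delta=\pi\delta_0^2$. \hfill $\Box$

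\section*{2. Zeros of quadratic forms along a curve}

In this section $E$ is any field of characteristic zero, and $C$ is a smooth projective geometrically integral curve over $E$, of genus $g$. Let $q$ be a form of dimension $N\geq5$ over $K=E(C)$, with polar form $B(x,y)=q(x+y)-q(x)-q(y)$. We assume that $q$ is isotropic over $K_z$ for every closed point $z$ of $C$.

Choose a nonempty finite set $\Sigma$ of closed points outside which $q$ extends to a nondegenerate quadratic bundle. For $z\in\Sigma$, choose a hyperbolic pair $e_z,e'_z$ over $K_z$, and a lattice containing this pair on which $q$ is integral. This defines a vector bundle $\Lambda$ on $C$ with a quadratic form $q:\Lambda\to\calo_C$, nondegenerate outside $\Sigma$. We omit the sign $\otimes$ between bundles. For a line bundle $\call$ on $C$, consider the reduced $E$-variety
$$
\cals_\call=\{x\in H^0(C,\Lambda\call) : q(x)=0,\ B(x,e'_z)\neq0 \mbox{ at each geometric point over each } z\in\Sigma\}.
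$$

Let $E'$ be a finite extension of $E$ such that $q$ is isotropic over $E'(C)$. An isotropic quadric is rational and so satisfies weak approximation. Hence there is an isotropic line subbundle $F\subset\Lambda_{E'}$ whose fibre at every point over $z\in\Sigma$ is spanned by $e'_z$. We fix $F$ and work over $E'$ for the rest of this section.

The map $\Lambda\to F^{-1}$ given by $B$ is surjective. Let $F^\perp$ be its kernel and $\Lambda'=F^\perp/F$. This bundle has rank $N-2$ and carries a form $q'$, nondegenerate outside $\Sigma$. At the generic point, $q$ is the sum of $q'$ and a hyperbolic plane. Put
$$c=\dim H^1(C,\Lambda'F),\qquad d=\deg(\call F^{-1}).$$
Note that $c$ does not depend on $\call$. We take $d$ large; in particular $d>2g$ and $H^1(C,\Lambda'\call)=0$.

Let $T$ be the open set of those $\beta\in H^0(C,\call F^{-1})$ which have no zero over $\Sigma$. The zero scheme $Z_\beta$ of $\beta$ has length $d$. Define
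$$
P=\{(\beta,w) : \beta\in T,\ w\in H^0(Z_\beta,\Lambda'\call),\ q'(w)=0\}.
$$
Let $P^+$ be the open subset on which $Z_\beta$ is reduced and $w$ vanishes nowhere.

The exact sequence $0\to\Lambda'\to\Lambda/F\to F^{-1}\to0$ allows us to lift $\beta$ to a section $y_\beta$ of $(\Lambda/F)\call$, depending linearly on $\beta$. The restriction of $y_\beta$ to $Z_\beta$ lies in $\Lambda'\call$. Multiplication by $\beta$ gives an exact sequence
$$
0\to H^0(\Lambda'F)\to H^0(\Lambda'\call)\to H^0(Z_\beta,\Lambda'\call)\stackrel{\partial}{\to}H^1(\Lambda'F)\to0. \eqno(1)
$$
Put $o(\beta,w)=\partial(w-y_\beta|_{Z_\beta})$, and let $P_0\subset P$ be the locus $o=0$.

\paragraph*{Lemma 2.1} Over $E'$, the variety $\cals_\call$ is a torsor over $P_0$ under the vector space $H^0(\Lambda'F)$.

\paragraph*{Proof.} Let $x\in\cals_\call$, let $y$ be its image in $(\Lambda/F)\call$, and let $\beta$ be its image in $\call F^{-1}$. The open condition on $x$ says exactly that $\beta\in T$, and $q(x)=0$ gives $q'(y|_{Z_\beta})=0$.

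Conversely, let $y$ be a section with these two properties. Locally, choose a lift $\tilde y$ and a generator $e$ of $F$. Then $q(\tilde y+\lambda e)=q(\tilde y)+\lambda\beta$, and $\beta$ divides $q(\tilde y)$. So $y$ has a unique isotropic lift. This also holds in families, since $Z_\beta$ is a relative Cartier divisor. By (1), the sections $y$ with given $\beta$ and given restriction $w$ exist if and only if $o(\beta,w)=0$, and they then form a torsor under $H^0(\Lambda'F)$. \hfill $\Box$

\vskip 3mm

In the next two lemmas we work over an algebraic closure of $E'$. If $z$ is a simple zero of $\beta$, we view the value $w(z)$ as a section on $Z_\beta$ supported at $z$. We call $(\beta,w)\in P$ {\it spanning} if the vectors $\partial w(z)$, for $z$ a simple zero of $\beta$, span $H^1(\Lambda'F)$.

\paragraph*{Lemma 2.2} The variety $P$ is irreducible. For $d$ large, the points which are not spanning form a constructible set of codimension greater than $c$.

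\paragraph*{Proof.} The variety $P$ is locally defined by $d$ equations in a vector bundle of rank $(N-2)d$ over $T$. So its components have dimension at least $\dim T+(N-3)d$.

Consider a zero of $\beta$ of multiplicity $\mu$. The solutions of $q'(w)=0$ at this point which vanish to order exactly $j<\mu/2$ have dimension
$$(N-2)(\mu-j)-(\mu-2j)\leq(N-3)\mu.$$
The other solutions have dimension at most $(N-2)\mu/2\leq(N-3)\mu$. Thus all fibres of $P\to T$ have dimension $(N-3)d$, and every component dominates $T$. The geometric generic fibre is a product of quadric cones of rank $N-2\geq3$, which are irreducible. Hence $P$ is irreducible.

A section $\beta$ with fewer than $d/2$ simple zeros has at most $3d/4$ distinct zeros. Such $\beta$ have codimension at least $d/4-g$ in $T$, and the same bound holds for their preimage in $P$.

Now let $\beta$ have at least $d/2$ simple zeros. By Serre duality, $(\beta,w)$ fails to be spanning if and only if there is a nonzero $\lambda\in H^0(\Lambda'^{\vee}F^{-1}\omega_C)$ with $\lambda(w(z))=0$ at all simple zeros $z$. The number of points at which such a $\lambda$ vanishes is at most a constant $c_1$ independent of $d$. At each of the other simple zeros, the condition $\lambda(w(z))=0$ cuts out a proper subvariety of the cone. Letting $\lambda$ vary, we get codimension at least $d/2-c_1-c$ in the fibre over $\beta$. \hfill $\Box$

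\vskip 3mm

Let $R$ be the variety of pairs $(\beta,\ell)$, where $\beta\in T$ has simple zeros and $\ell$ is an isotropic line subbundle of $\Lambda'|_{Z_\beta}$. It is smooth and projective over a dense open subset of $T$. Its fibre over a rational point $\beta$ is the product of Weil restrictions
$$
\prod_{z\in Z_\beta}{\rm Res}_{E'(z)/E'}\,Q'_z, \eqno(2)
$$
where $Q'_z$ is the smooth quadric of dimension $N-4\geq 1$ defined by $q'$ at $z$.

\paragraph*{Lemma 2.3} For $d$ large, $P_0$ is nonempty and irreducible. It is birational over $E'$ to the product of $R$ and an affine space.

\paragraph*{Proof.} Let $R^\circ\subset R$ be the open set on which $\partial:H^0(Z_\beta,\ell\call)\to H^1(\Lambda'F)$ is surjective. It is nonempty by (2.2). The solutions $w\in H^0(Z_\beta,\ell\call)$ of $o(\beta,w)=0$ form an affine bundle over $R^\circ$, defined over $E'$. In particular $P_0$ is nonempty. The spanning points of $P_0\cap P^+$ form an open subset of this bundle, so it is enough to show that they are dense in $P_0$.

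Let $W$ be a component of $P_0$. Then $\dim W\geq\dim P-c$, so a general point of $W$ is spanning by (2.2). Suppose that $W$ does not meet $P^+$. For a spanning point $(\beta,w)\in W$, choose simple zeros $z_1,\dots,z_c$ such that the $\partial w(z_j)$ form a basis. For $t\in\Gm^c$, let $w^t$ be obtained from $w$ by multiplying each $w(z_j)$ by $t_j$. Then $(\beta,w^t)\in P\setminus P^+$, and
$$
o(\beta,w^t)=\sum_j(1-t_j^{-1})\,\partial w^t(z_j).
$$
Hence $(\beta,w^t)$ and the points $z_j$ determine $t$ and $w$. There are only finitely many choices of the $z_j$, so
$$\dim(P\setminus P^+)\geq\dim W+c\geq\dim P.$$
This is impossible, because $P$ is irreducible and $P^+$ is nonempty. \hfill $\Box$

\paragraph*{Proposition 2.4} Let $E'$ be a finite extension of $E$ such that $q$ is isotropic over $E'(C)$. Assume one of the following:
\begin{enumerate}
\item[(a)] every finite extension of $E'$ has $u$-invariant at most $N-3$;
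\item[(b)] $q$ has Witt index at least 2 over $E'(C)$.
\end{enumerate}
Then, for every $\call$ of sufficiently large degree, the smooth locus $S$ of $\cals_\call$ is a geometrically integral, rationally connected $E$-variety. It has an $E'$-point and satisfies weak approximation over $E'$.

\paragraph*{Proof.} By (2.1) and (2.3), $S_{E'}$ is geometrically integral and stably birational to $R$. The variety $R$ is fibred over an open subset of an affine space, with geometrically rational fibres. So it is rationally connected ([GHS], Corollary 1.3).

Each quadric $Q'_z$ in (2) has an $E'(z)$-point. In case (a) this holds because $q'$ has dimension $N-2$. In case (b) it follows by specializing a zero of $q'$ over $E'(C)$. Thus the fibres of $R$ over $E'$-points are $E'$-rational, and $R(E')$ is Zariski dense.

Given points of $R$ over finitely many completions of $E'$, approximate their images in $T$ by an $E'$-point $\beta$. By the implicit function theorem, the fibre over $\beta$ has local points close to the given ones. We conclude by weak approximation in that fibre. \hfill $\Box$

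\section*{3. Gluing along rational curves}

We return to the function field $E=k(Y)$ of \S1. Let $\overline S$ be a smooth projective rationally connected variety. A morphism $\gamma:\mathbf P^1\to\overline S$ is {\it very free} if $\gamma^*T_{\overline S}$ is ample. In that case $H^1(\gamma^*T_{\overline S}(-2))=0$, so the evaluation map $\gamma\mapsto(\gamma(0),\gamma(\infty))$ is smooth on the scheme of very free morphisms. We use the following theorem of Koll\'ar ([Ko], 1.4 and 1.10): over a large field, for instance a complete nontrivially valued field, every rational point of $\overline S$ is the image of a rational point under a very free morphism defined over that field.

\paragraph*{Theorem 3.1} Let $S$ be a smooth, geometrically integral, rationally connected variety over $E$. Let $\{\Omega_i\}$ be a covering of $Y\an$ by connected open sets. Suppose that each $\calm(\Omega_i)$ contains a finite extension $E_i$ of $E$ over which $S$ has a rational point and satisfies weak approximation. Then $S(E)\neq\emptyset$.

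\paragraph*{Proof.} The hypotheses pass to dense open subsets of $S$. So we may assume that $S$ is closed in $\mathbf A^s$ and that the first $m$ coordinates give an \'etale map $u:S\to\mathbf A^m$. Let $\overline S$ be a resolution of the closure of $S$ in $\mathbf P^s$ which is an isomorphism over $S$. Let $H$ be the scheme of very free morphisms $\gamma:\mathbf P^1\to\overline S$ with $\gamma(0),\gamma(\infty)\in S$, and let ${\rm ev}:H\to S\times S$ be the evaluation map.

\vskip 2mm
{\it Step 1: choice of the local points.} Take $f$ and $r$ as in (1.4), and put $U_1=\{|f|\leq r\}$ and $U_2=\{|f|\geq r\}$. The set $U_1\cap U_2$ is finite and contains no rigid point. For each connected component $W$ of $U_1$ or $U_2$, choose $i$ with $W\subset\Omega_i$ and write $E_W=E_i$.

For each component $W'$ of $U_2$, choose any $x_{W'}\in S(E_{W'})$. Let $y\in U_1\cap W'$. By Koll\'ar's theorem and the smoothness of ${\rm ev}$, the set
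$$
O_y=\{x\in S(E_y) : (x,x_{W'})\in{\rm ev}(H(E_y))\}
$$
is nonempty and open. Let $W$ be a component of $U_1$. The points $y\in W\cap U_2$ define inequivalent valuations of $E_W$, with completions $E_y$. By weak approximation, there is $x_W\in S(E_W)$ lying in $O_y$ for all these $y$.

The $x_W$ define a meromorphic point $x_1$ of $S$ on a neighbourhood of $U_1$, and the $x_{W'}$ define a meromorphic point $x_2$ on a neighbourhood of $U_2$. By (1.2), for each $y\in U_1\cap U_2$ there is $\gamma_y\in H(\calm_y)$ with $\gamma_y(0)=x_1$ and $\gamma_y(\infty)=x_2$.

\vskip 2mm
{\it Step 2: deformations.} For $r_1<r<r_2$ in $|k^*|^{\mathbf Q}$, put
$$
W_1=\{|f|\leq r_1\},\quad A=\{r_1\leq|f|\leq r_2\},\quad W_2=\{|f|\geq r_2\},\quad A_j=W_j\cap A.
$$
These sets and the sets $W_j\cup A$ are strictly affinoid. As $r_1$ and $r_2$ tend to $r$, the sets $A$ run through a basis of neighbourhoods of $U_1\cap U_2$. In particular, by shrinking $A$ we may avoid the zeros and poles of finitely many given meromorphic functions.

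We may assume that $x_j$ is defined on $W_j\cup A$. Let $\theta_j$ be the formal inverse of $u-u(x_j)$ at $x_j$, and let $\delta_j\in\calo(W_j\cup A)$ be given by (1.5). After shrinking $A$, the point $x_j$ has no pole on $A$ and $\delta_j$ is a unit on $A$. Then $\theta_j$ has coefficients in $\calo(A)$ and a positive radius of convergence.

On an affine neighbourhood of $\gamma_y$ in $H$, the map from the universal curve to $\mathbf P^s$ is given by polynomials $G_0(\tau),\dots,G_s(\tau)$. Since $0$ and $\infty$ map to $S$, the constant and leading coefficients of $G_0$ are units and $\deg G_l\leq\deg G_0$. By the smoothness of ${\rm ev}$, there is a subscheme through $\gamma_y$ on which
$$
a=u(\gamma(0))-u(x_1),\qquad b=u(\gamma(\infty))-u(x_2)
$$
are \'etale coordinates. We apply (1.5) to this subscheme near each $y$, including the coefficients of the $G_l$ among the coordinates, and shrink $A$ again. These coefficients then become power series in $(a,b)$ over $\calo(A)$ with positive radius of convergence. We may also assume that the constant and leading coefficients of $G_0$ are units of $\calo(A)$ at $a=b=0$.

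Put $\gamma(a,b;\tau)=(G_1/G_0,\dots,G_s/G_0)$. This satisfies the equations of $S$. Its expansions at $\tau=0$ and $\tau=\infty$ give
$$
u(\gamma)=u(x_1)+a+\tau R_1(a,b,\tau),\qquad u(\gamma)=u(x_2)+b+\tau^{-1}R_2(a,b,\tau^{-1}),
$$
where $R_1$ and $R_2$ are power series over $\calo(A)$ which converge on a closed polydisc of some radius $\varepsilon>0$. Since $u$ is \'etale, the two expansions of $\gamma$ itself are
$$
\theta_1\big(a+\tau R_1(a,b,\tau)\big)\qquad\mbox{and}\qquad\theta_2\big(b+\tau^{-1}R_2(a,b,\tau^{-1})\big). \eqno(3)
$$

\vskip 2mm
{\it Step 3: gluing.} Now fix $A$. Choose $e\geq1$ and $\lambda\in k^*$ with $r_1^e<|\lambda|<r_2^e$, and substitute
$$\tau=(f^e/\lambda)^M\in\calo(A)^*.$$
As $M\to\infty$, the norm of $\tau$ on $A_1$ and the norm of $\tau^{-1}$ on $A_2$ tend to zero. We look for $\xi_j\in\calo(W_j)^m$ and $a,b\in\calo(A)^m$ such that
$$
\begin{array}{ll}
\delta_1\xi_1-a=\tau R_1(a,b,\tau)&\mbox{on }A_1,\\
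\delta_2\xi_2-b=\tau^{-1}R_2(a,b,\tau^{-1})&\mbox{on }A_2.
\end{array} \eqno(4)
$$
Write (4) as $L(\zeta)=\Phi_M(\zeta)$, where $\zeta=(\xi_1,\xi_2,a,b)$.

Tate's acyclicity theorem for $W_j\cup A$ gives $\calo(W_j)+\calo(A)=\calo(A_j)$. As $\delta_j$ is a unit on $A$, the bounded linear map $L$ is surjective. By the open mapping theorem, there is a constant $\kappa$, independent of $M$, such that every $h$ has a preimage of norm at most $\kappa\|h\|$. On the ball of radius $\varepsilon$, the supremum and the Lipschitz constant of $\Phi_M$ tend to zero as $M\to\infty$.

Put $\zeta_0=0$. Using preimages as above, choose $\zeta_1$ with $L(\zeta_1)=\Phi_M(0)$, and then $\zeta_{n+1}$ with
$$L(\zeta_{n+1}-\zeta_n)=\Phi_M(\zeta_n)-\Phi_M(\zeta_{n-1}).$$
For large $M$ this sequence converges to a solution of (4), whose norm tends to zero as $M\to\infty$.

Take $M$ large. Then $G_0(\tau)$ is a unit on $A_1$. Every component of $A$ meets $A_1$, since $f$ is finite and flat, so $G_0(\tau)$ is not a zero divisor on $A$. We thus have meromorphic points of $S$
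$$
\theta_1(\delta_1\xi_1)\ \mbox{ on }W_1,\qquad\gamma(a,b;\tau)\ \mbox{ on }A,\qquad\theta_2(\delta_2\xi_2)\ \mbox{ on }W_2.
$$
By (3) and (4), they agree on $A_1$ and $A_2$. Their coordinates therefore glue to meromorphic functions on $Y\an$, that is, to elements of $E$. These satisfy the equations of $S$. \hfill $\Box$

\section*{4. The local-global principle}

Let $K$ be the function field of a surface over $k$. Choose $t\in K$ transcendental over $k$, and let $E$ be the algebraic closure of $k(t)$ in $K$. Then $E=k(Y)$ as in \S1, and $K=E(C)$ for a smooth projective geometrically integral curve $C$ over $E$.

\paragraph*{Lemma 4.1} Let $q$ be a form over $K$ of dimension at least 5, and let $j\in\{1,2\}$. Suppose that $i(q_{K_v})\geq j$ for all $v\in V(K)$. Then every $y\in Y\an$ has a connected open neighbourhood $\Omega$ such that $\calm(\Omega)$ contains a finite extension $E'$ of $E$ with $i(q_{E'(C)})\geq j$.

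\paragraph*{Proof.} We first show that $i(q_{E_y(C)})\geq j$. By (1.1) over the complete field $E_y$, it is enough to check this over the completion at each $v\in V(E_y(C))$. If $v$ is nontrivial on $K$, its restriction lies in $V(K)$ and the hypothesis applies. Otherwise $v$ is trivial on $E_y$. Its residue field is then a finite extension of $E_y$ containing $K$. This field is complete, so it contains $K_{v'}$ for some $v'\in V(K)$. Thus $q$ has Witt index at least $j$ over the residue field of $v$, and Hensel's lemma applies.

The isotropic $j$-frames of $q$ with poles bounded by a given divisor on $C$ form an $E$-variety. We have shown that one of these varieties has an $E_y$-point. By (1.2), it has a point over a finite extension $E'\subset\calm_y$ of $E$. A primitive element of $E'$ is defined on a connected open neighbourhood of $y$. \hfill $\Box$

\vskip 3mm

Let $u_1(k)$ be the supremum of the $u$-invariants of function fields of curves over $k$.

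\paragraph*{Theorem 4.2} Let $k$ be a complete discretely valued field of characteristic zero and $K$ the function field of a surface over $k$. Let $q$ be a form over $K$ of dimension $N\geq5$. Assume one of the following:
\begin{enumerate}
\item[(a)] $N\geq u_1(k)+3$, and $q$ is isotropic over $K_v$ for all $v\in V(K)$;
\item[(b)] $q$ has Witt index at least 2 over $K_v$ for all $v\in V(K)$.
\end{enumerate}
Then $q$ is isotropic over $K$. If the residue characteristic is not 2, it is enough to assume (a) or (b) for divisorial valuations.

\paragraph*{Proof.} The last assertion follows from the first by (1.3). The closed points of $C$ define valuations in $V(K)$, so the constructions of \S2 apply to $q$. Put $j=1$ in case (a) and $j=2$ in case (b). By (4.1) and compactness, $Y\an$ is covered by finitely many connected open sets $\Omega_i$, with finite extensions $E_i\subset\calm(\Omega_i)$ of $E$ such that $i(q_{E_i(C)})\geq j$.

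Choose a line bundle $\call$ on $C$ whose degree is so large that (2.4) holds for all the $E_i$. Then the smooth locus $S$ of $\cals_\call$ satisfies the hypotheses of (3.1), and so has an $E$-point. This point is a nonzero section $x$ of $\Lambda\call$ with $q(x)=0$. \hfill $\Box$

\vskip 3mm

For a $p$-adic field we have $u_1(k)=8$ ([PS] for $p\neq2$, [L] in general). Part (i) of the theorem in the introduction follows. We can also recover the anisotropic dimension of a form from the completions.

\paragraph*{Corollary 4.3} Let $k$ and $K$ be as in (4.2), and let $q$ be any form over $K$. Let $n$ be the dimension of its anisotropic part, and $m$ the largest dimension of the anisotropic part of $q_{K_v}$ for $v\in V(K)$. Then $m\leq n\leq\max(m+2,4)$. If $k$ is $p$-adic and $m\geq9$, then $n=m$.

\paragraph*{Proof.} We may assume that $q$ is anisotropic. Its local Witt indices are at least $(n-m)/2$, which is an integer. The first assertion follows from (4.2)(b). If $n>m\geq9$, then $n\geq11$ and $q$ is locally isotropic, contrary to (4.2)(a). \hfill $\Box$

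\section*{5. Counterexamples}

In this section $k$ is a $p$-adic field with valuation $v$, normalized by $v(\pi)=1$, and $n\geq2$. Choose multiplicatively independent parameters $\pi_1,\dots,\pi_n$ of $k$. The Tate curves $X_i=\Gm/\pi_i^{2\mathbf Z}$ are pairwise non-isogenous. Let $X=X_1\times\dots\times X_n$ and $K=k(X)$. We view the elements of $K$ as periodic meromorphic functions of $(z_1,\dots,z_n)\in\Gm^n$.

We use two kinds of \'etale double covers. The squaring map $\Gm/\pi_i^{\mathbf Z}\to X_i$ gives an extension $k(X_i)(\sqrt{m_i})$. Since $\sqrt{m_i}$ is an odd function of $\sqrt{z_i}$, the function $m_i$ is $z_i$ times the square of a meromorphic function on $\Gm$. The natural map $X_1'=\Gm/\pi_1^{4\mathbf Z}\to X_1$ gives an extension $K'=K(\sqrt\chi)$, whose nontrivial automorphism $\sigma$ is $z_1\mapsto\pi_1^2z_1$. This second cover is a local isomorphism of Berkovich spaces.

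Let $\varphi_0$ be the norm form of the quaternion division algebra over $k$. Define
$$
\varphi=\varphi_0\otimes\langle1,-m_1\rangle\otimes\dots\otimes\langle1,-m_{n-1}\rangle,\qquad q=\varphi\perp-m_n\langle1,-\chi\rangle.
$$
The form $q$ has dimension $2^{n+1}+2$.

For $\rho\in\mathbf R^j$, let $v_\rho$ be the monomial valuation with $v_\rho(z_i)=\rho_i$. Call $\rho$ {\it generic} if $1,\rho_1,\dots,\rho_j$ are linearly independent over $\mathbf Q$. The completion $L_\rho$ of $k(z_1,\dots,z_j)$ then consists of the Laurent series which converge for $v_\rho$. Its value group is $\mathbf Z\oplus\bigoplus\mathbf Z\rho_i$.

\paragraph*{Lemma 5.1} For generic $\rho$ in $\mathbf R^{n-1}$ or $\mathbf R^n$, the form $\varphi$ is anisotropic over $L_\rho$. In the second case, the coefficient of $\rho_n$ in the valuation of any nonzero value of $\varphi$ is even.

\paragraph*{Proof.} The function $\frac12v\circ\varphi_0$ is the valuation of the quaternion algebra. With respect to it, a nonzero vector $y=\sum y_az^a$, with $y_a\in k^4$, has a unique dominant term. If this term has exponent $a$, then $v_\rho(\varphi_0(y))=v(\varphi_0(y_a))+2a\cdot\rho$. Over $L_\rho$, the form $\varphi$ is a sum of copies of $\pm\varphi_0$ multiplied by the distinct squarefree monomials in $z_1,\dots,z_{n-1}$. The nonzero values of different summands therefore have different valuations, and both assertions follow. \hfill $\Box$

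\paragraph*{Theorem 5.2} The form $q$ is anisotropic over $K$ and isotropic over $K_w$ for every $w\in V(K)$.

\paragraph*{Proof.} Let $w\in V(K)$. If $w$ extends $v$, it is a point of $X\an$, so $\chi$ is a square in $K_w$. If $w$ is trivial on $k$, let $x\in X$ be its centre. The divisors of $\chi$ and of the $m_i$ are even, so $q$ has good reduction at $x$. The field $k(x)$ has transcendence degree at most $n-1$, hence $u$-invariant at most $2^{n+1}$ ([L]). By Hensel's lemma, $q$ is isotropic over $K_w$.

Suppose that $q$ is isotropic over $K$. Both $\varphi$ and $\langle1,-\chi\rangle$ are anisotropic, so
$$
\varphi(y)=m_n\,\xi\,\sigma(\xi) \eqno(5)
$$
for some vector $y$ over $K$ and some $\xi\in K'^*$.

We first normalize $\xi$. Let $K_0$ be the function field of $X_1\times\dots\times X_{n-1}$, so that $K=K_0(X_n)$ and $K'=K_0(\sqrt\chi)(X_n)$. Call a closed point of $(X_n)_{K_0}$ {\it anisotropic} if $\varphi$ remains anisotropic over its residue field. At such a point $\varphi(y)$ and $m_n$ have even order. By (5), if the point splits in $K'$, the orders of $\xi$ at the two points above it have the same parity. Hence there is a divisor $\Delta$ on $(X_n)_{K_0}$ whose pull-back is congruent to ${\rm div}(\xi)$ modulo 2 above all anisotropic points.

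Since the $X_i$ are pairwise non-isogenous, $X_n(K_0)=X_n(k)$. So $\Delta$ is linearly equivalent to a divisor defined over $k$. After multiplying $\xi$ and $y$ by an element of $K^*$, we may assume that $\Delta$ itself is defined over $k$. Let $\Theta\subset\mathbf Q$ be the set of valuations of the points of $\Gm$ above its support. It is a finite union of cosets of $2\mathbf Z$.

The function $\rho\mapsto v_\rho(\xi)$ on $\mathbf R^n$ is continuous and piecewise affine with integral coefficients. On its domains of linearity, let $s(\rho)\in\mathbf Z/2\mathbf Z$ be its slope in the direction $\rho_n$, taken modulo 2. By (5) and (5.1),
$$
s(\rho)+s(\rho+(2,0,\dots,0))=1 \eqno(6)
$$
for generic $\rho$.

We claim that $s$ can change only across walls contained in a hyperplane $\rho_n=\theta$ with $\theta\in\Theta$. Consider any other wall. If it is parallel to the $\rho_n$-axis, the slope in that direction is the same on both sides, by continuity. Otherwise the wall has an interior point $(\rho',\rho_n)$ with $\rho'\in\mathbf R^{n-1}$ generic and $\rho_n\notin\Theta$. Put $L=L_{\rho'}$, which contains $K_0(\sqrt\chi)$, and view $\xi$ as a meromorphic function on $(\Gm)_L$. By the theory of Newton polygons, the change of slope is, up to sign,
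$$
\sum_{z}{\rm ord}_z(\xi)\,[L(z):L],
$$
where $z$ runs over the zeros and poles of $\xi$ of valuation $\rho_n$. Suppose that one term is odd. Then $\varphi$ is anisotropic over $L(z)$, by (5.1) and Springer's theorem. So $z$ lies above an anisotropic point of $(X_n)_{K_0}$. As ${\rm ord}_z(\xi)$ is odd, that point is in the support of $\Delta$. This contradicts $\rho_n\notin\Theta$ and proves the claim.

Thus $s$ is constant on each connected component of $\mathbf R^{n-1}\times(\mathbf R\setminus\Theta)$, which contradicts (6). \hfill $\Box$

\paragraph*{Corollary 5.3} Let $n=2$. For $3\leq N\leq10$, there is an anisotropic form of dimension $N$ over $K$ which is isotropic over $K_w$ for all $w\in V(K)$.

\paragraph*{Proof.} Diagonalize $\varphi_0$ over $k$. Let $\psi$ consist of $N-2$ of the eight resulting diagonal entries of $\varphi$, and put $q_N=\psi\perp-m_2\langle1,-\chi\rangle$. This is a subform of $q$, so it is anisotropic.

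If $w$ extends $v$, or is trivial on $k$ and centred at a closed point of $X$, then $\chi$ is a square in $K_w$. Suppose that $w$ is trivial on $k$ and centred at the generic point $x$ of a curve. The cover defined by $\chi$ splits at every point of $X\an$, including the closed points of $X$. It therefore splits over the completion of $k(x)$ at every valuation in $V(k(x))$. By (1.1), the reduction of $q_N$ is isotropic over $k(x)$, and so $q_N$ is isotropic over $K_w$. \hfill $\Box$

\vskip 3mm

This proves part (ii) of the theorem in the introduction.

\paragraph*{Remark 5.4} Binary forms over the function field of a surface do satisfy the principle: by Bertini's theorem, a nontrivial double cover remains nontrivial over a general curve. Thus, for $N\geq2$, the Hasse principle for isotropy holds in dimension $N$ over the function fields of all surfaces over a given $p$-adic field if and only if $N=2$ or $N\geq11$.

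\section*{References}

\begin{enumerate}

\item[{[AS]}] Auel, A. and Suresh, V., \emph{Failure of the local-global principle for isotropy of quadratic forms over function fields, Algebra Number Theory} {\bf 18} (2024).

\item[{[BW]}] Benoist, O. and Wittenberg, O., \emph{The tight approximation property, J. reine angew. Math.} {\bf 776} (2021), 151--200.

\item[{[B1]}] Berkovich, V.G., \emph{Spectral Theory and Analytic Geometry over Non-Archimedean Fields}, American Mathematical Society, 1990.

\item[{[B2]}] Berkovich, V.G., \emph{\'Etale cohomology for non-Archimedean analytic spaces, Publ. Math. I.H.\'E.S.} {\bf 78} (1993), 5--161.

\item[{[BL]}] Bosch, S. and L\"utkebohmert, W., \emph{Formal and rigid geometry I, Math. Ann.} {\bf 295} (1993), 291--317.

\item[{[Ca]}] Cassady, C., \emph{Hasse principles for quadratic forms over function fields}, arXiv:2204.06368.

\item[{[CPS]}] Colliot-Th\'el\`ene, J.-L., Parimala, R. and Suresh, V., \emph{Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves, Comment. Math. Helv.} {\bf 87} (2012), 1011--1033.

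\item[{[CJS]}] Cossart, V., Jannsen, U. and Saito, S., \emph{Desingularization: Invariants and Strategy}, Lecture Notes in Math. 2270, Springer, 2020.

\item[{[CP]}] Cossart, V. and Piltant, O., \emph{Resolution of singularities of arithmetical threefolds, J. Algebra} {\bf 529} (2019), 268--535.

\item[{[FP]}] Fresnel, J. and van der Put, M., \emph{Rigid Analytic Geometry and its Applications}, Birkh\"auser, 2004.

\item[{[GHS]}] Graber, T., Harris, J. and Starr, J., \emph{Families of rationally connected varieties, J. Amer. Math. Soc.} {\bf 16} (2003), 57--67.

\item[{[HHK]}] Harbater, D., Hartmann, J. and Krashen, D., \emph{Applications of patching to quadratic forms and central simple algebras, Invent. Math.} {\bf 178} (2009), 231--263.

\item[{[HT]}] Hassett, B. and Tschinkel, Y., \emph{Spaces of sections of quadric surface fibrations over curves, Contemp. Math.} {\bf 564} (2012), 227--249.

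\item[{[HB]}] Heath-Brown, D.R., \emph{Zeros of systems of $p$-adic quadratic forms, Compos. Math.} {\bf 146} (2010), 271--287.

\item[{[JHS]}] de Jong, A.J., He, X. and Starr, J., \emph{Families of rationally simply connected varieties over surfaces and torsors for semisimple groups, Publ. Math. I.H.\'E.S.} {\bf 114} (2011), 1--85.

\item[{[Ko]}] Koll\'ar, J., \emph{Rationally connected varieties over local fields, Ann. of Math.} {\bf 150} (1999), 357--367.

\item[{[L]}] Leep, D.B., \emph{The $u$-invariant of $p$-adic function fields, J. reine angew. Math.} {\bf 679} (2013), 65--73.

\item[{[M]}] Mehmeti, V., \emph{Patching over Berkovich curves and quadratic forms, Compos. Math.} {\bf 155} (2019), 2399--2438.

\item[{[PS]}] Parimala, R. and Suresh, V., \emph{The $u$-invariant of the function fields of $p$-adic curves, Ann. of Math.} {\bf 172} (2010), 1391--1405.

\item[{[Sc]}] Scharlau, W., \emph{Quadratic and Hermitian Forms}, Springer, 1985.

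\item[{[W]}] Wittenberg, O., \emph{Some aspects of rational points and rational curves, Proc. Int. Cong. Math. 2022}, Vol. 3, 2346--2368.

\end{enumerate}

\end{document}
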